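\documentclass[11pt]{amsproc}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\com}{\operatorname{com}}
\newcommand{\Csp}{\mathcal{C}_{\rm sp}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\jb}[1]{\langle #1\rangle}

\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Global solutions of the conservative stochastic Cahn--Hilliard equation on $\R^2$ and $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
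We study the renormalized stochastic Cahn--Hilliard equation driven by the divergence of space-time white noise (Model B, or conservative $\Phi^4_d$ dynamics) in infinite volume, in dimensions $d=2,3$. We prove that it has a unique global solution, for every value of the temperature parameter and every initial value with H\"older regularity $-3/4$ and subpolynomial growth. The solutions with mollified noise on large tori converge to it almost surely, however the two cutoffs are removed, and the finite-volume error is stretched exponentially small. The main step is an a priori bound which is polynomial in the local size of the data and independent of the volume. It follows from a localized $H^{-1}$ energy estimate for the time increments of the solution.
\end{abstract}

\maketitle

\section{Introduction}

Regularity structures and paracontrolled calculus~\cite{Hai14,GIP15} solve many singular stochastic partial differential equations for short times and in finite volume. Phase transitions and coarsening, however, concern infinite systems. For the non-conservative $\Phi^4_d$ dynamics, which is Model A in the classification of~\cite{HH77}, global solutions have been constructed on $\R^2$ in~\cite{MW17a} and on $\R^3$ in~\cite{GH19}, see also~\cite{MoW20,CG25}. These works use the damping effect of the cubic term, through $L^p$ estimates or the maximum principle.

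This article deals with the conservative counterpart, Model B, which is the standard description of phase separation in a binary mixture with thermal fluctuations:
\begin{equation}\label{eq:SPDE}
\partial_tX+A\bigl(AX+X^3+(\mu-\infty)X\bigr)=\sqrt2\,\nabla\cdot\xi,\qquad X(0)=X_0,\qquad (t,x)\in(0,T]\times\R^d.
\end{equation}
Here $d\in\{2,3\}$, $-A$ is the Laplace operator, $\xi$ is an $\R^d$-valued space-time white noise, the parameter $\mu\in\R$ measures the temperature, and $\infty$ stands for the renormalization.

Our objective is to solve the infinite-volume problem for~\eqref{eq:SPDE}. The tools used for Model A are not available. There is no maximum principle, and the conservation law removes the damping: without noise, every constant is a solution. Mass can even arrive from infinity in finite time, as shown by the noiseless solution $x_1/\sqrt{1-12t}$. Since the noise is unbounded in space, this scenario has to be excluded.

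The main result is that~\eqref{eq:SPDE} has a unique global solution with subpolynomial growth, and that it is the thermodynamic limit of the finite systems. If $X_{\eps,L}$ is the solution on the torus of side $L$ with noise mollified at scale $\eps$, then almost surely
\begin{equation}\label{eq:resultintro}
\sup_{0\le t\le T}\|X_{\eps,L}(t)-X(t)\|\le C\bigl(\eps^{c}+e^{-c\sqrt L}\bigr)
\end{equation}
in a weighted H\"older norm, with $C$ random and $c>0$ deterministic. No smallness condition is imposed, and the initial value may be far from equilibrium. The precise statements are Theorems~\ref{theo:main} and~\ref{theo:conv}.

Let us describe the earlier work. Funaki~\cite{Fun89} solved the equation on the line, where no renormalization is needed, for Lipschitz nonlinearities. R\"ockner, Yang and Zhu~\cite{RYZ21} proved global well-posedness and ergodicity on the two-dimensional torus. They point out that their $H^{-1}$ bound is too weak to be combined with the local theory. On $\R^2$ they observe that Dirichlet forms provide a probabilistically weak solution, and leave its study for the future. The recent preprints~\cite{Yam26,RA26} also concern the two-dimensional torus. See~\cite{Gha26} for a paracontrolled approach to the stochastic Cahn--Hilliard equation, and~\cite{Zha26} for a derivation from Kawasaki dynamics in dimension one. Without noise, solutions of infinite energy are studied in~\cite{CM95,PZ13}. To our knowledge, neither strong existence nor uniqueness was known for~\eqref{eq:SPDE} on $\R^2$ or on $\R^3$.

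The stability estimates for~\eqref{eq:SPDE} are exponential in a power of the size of the solutions. To let $L\to\infty$, one therefore needs a bound of order $L^\delta$ with $\delta$ very small, and estimates which lose a fixed power of the volume are not sufficient. Theorem~\ref{theo:apriori} gives a bound which is polynomial in the data and does not involve the volume.

Its proof uses an $H^{-1}$ energy estimate, as do Br\'ehier, Cui and Wang~\cite[Lemma~4.3]{BCW22}, who estimate the linearized Cahn--Hilliard flow in order to prove weak error estimates. They subtract a reference function with the same initial value and estimate the difference in $H^{-1}$, where the cubic term has a sign. They keep the time integral of the dissipation, and convert it into a stronger bound at fixed time. The outcome is polynomial, instead of exponential, in the size of the field. We similarly estimate the increment $v(\sigma)-v(s)$ of the regular part $v$ of the solution, with a localized $H^{-1}$ norm. The dissipation then controls the increment of a local free energy $E$, and one obtains
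\[
\frac1{t-s}\int_s^tE(\sigma)\,d\sigma\le(1+\text{small})\,E(s).
\]
Read as a differential inequality in $s$, this bounds the average of $E$ on very short intervals ending at $t$. The free energy itself is never differentiated.

Several other ingredients are borrowed. The displayed inequality is a perturbed form of the variational inequality for convex gradient flows~\cite{Bre73}. Weights whose width depends on the size of the data are used in~\cite{PZ13}, and cutoffs of the noise which depend on the size of the solution in~\cite{GH19,HR24}. The comparison of successive tori goes back to~\cite{Bou00}, and the treatment of growing coefficients in the stability estimate is a variant of~\cite{HL15}. The local theory and the stochastic estimates adapt~\cite{CC18,MW17b,MWX17} to a fourth order operator.

Some questions remain. We do not treat invariant measures or long times, and we do not know whether all initial values with sublinear growth are admissible. No attempt is made to optimize the exponents.

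Section~\ref{sec:setting} introduces the function spaces, the noise and the notion of solution, and Section~\ref{sec:main} states the main results. The local theory is given in Section~\ref{sec:local} and the volume-independent bound in Section~\ref{sec:apriori}. The main results are proved in Section~\ref{sec:limit}, and the estimates on the noise in Section~\ref{sec:noise}.

\section{Setting}\label{sec:setting}

\subsection{Notation}

We fix $d\in\{2,3\}$, $T\in(0,\infty)$, $\mu\in\R$ and $\kappa=1/100$. Constants $C,c\in(0,\infty)$ may depend on these parameters, on the exponents of the norms and on fixed cutoff functions, but never on $\eps$ or $L$. Set $P_t=e^{-tA^2}$ and
\[
\J F(t)=\int_0^tAP_{t-s}F(s)\,ds.
\]

A weight is a positive function $w$ such that $w(x)\le C_we^{C_w\sqrt{|x-x'|}}w(x')$ for all $x,x'\in\R^d$. We use products of powers of
\[
\rho_\delta(x)=(1+|x|)^{-\delta},\qquad \omega(x)=e^{-\sqrt{|x|}}.
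\]
Let $(\Delta_j)_{j\ge-1}$ be the Littlewood--Paley blocks of a radial dyadic partition of unity $(\chi_j)_{j\ge-1}$ of Gevrey class $3/2$. Their kernels decay like $e^{-c|2^jx|^{2/3}}$. For a tempered distribution $f$, set
\[
\|f\|_{L^\infty,w}=\|wf\|_{L^\infty},\qquad \|f\|_{\alpha,w}=\sup_{j\ge-1}2^{j\alpha}\|\Delta_jf\|_{L^\infty,w}.
\]
The index $w$ is omitted when $w=1$. The space $\Csp^\alpha$ of distributions with subpolynomial growth is the Fr\'echet space defined by the norms $\|\cdot\|_{\alpha,\rho_\delta}$, $\delta>0$. With $S_j=\sum_{i\le j-2}\Delta_i$, let
\[
f\prec g=\sum_{j\ge1}S_jf\,\Delta_jg,\qquad f\circ g=\sum_{|i-j|\le1}\Delta_if\,\Delta_jg,\qquad \com(f,g,h)=(f\prec g)\circ h-f\,(g\circ h),
\]
so that $fg=f\prec g+f\circ g+g\prec f$.

\subsection{Auxiliary inequalities}

We use the classical paraproduct and commutator estimates, see~\cite{GIP15}, and~\cite{MW17a,MP19} for this class of weights:
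\begin{equation}\label{eq:para}
\begin{aligned}
\|f\prec g\|_{\beta,w_1w_2}&\le C\|f\|_{L^\infty,w_1}\|g\|_{\beta,w_2},\\
\|f\prec g\|_{\alpha+\beta,w_1w_2}&\le C\|f\|_{\alpha,w_1}\|g\|_{\beta,w_2}&&\text{if }\alpha<0,\\
\|f\circ g\|_{\alpha+\beta,w_1w_2}&\le C\|f\|_{\alpha,w_1}\|g\|_{\beta,w_2}&&\text{if }\alpha+\beta>0,\\
\|\com(f,g,h)\|_{\beta+\beta',w_1w_2w_3}&\le C\|f\|_{\alpha,w_1}\|g\|_{\beta,w_2}\|h\|_{\beta',w_3}&&\text{if }0<-\beta-\beta'<\alpha<1.
\end{aligned}
\end{equation}
If $f$ vanishes on $\{|x|<R\}$ with $R\ge2$, and $|\alpha|<2$, then multiplying $f$ by a smooth cutoff and using~\eqref{eq:para} gives
\begin{equation}\label{eq:vanish}
\|f\|_{\alpha,\omega}\le Ce^{-\sqrt R/2}\|f\|_{\alpha,\rho_1}.
\end{equation}

The kernel of $P_1$ and its derivatives decay like $e^{-c|x|^{4/3}}$. Hence the usual smoothing inequalities hold with weights: for $t\in(0,T]$ and $\beta\ge\alpha$,
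\begin{equation}\label{eq:smoothing}
\|P_tf\|_{\beta,w}\le Ct^{-\frac{\beta-\alpha}4}\|f\|_{\alpha,w},\qquad \|(P_t-I)f\|_{L^\infty,w}\le Ct^{\frac1{16}}\|f\|_{\frac14,w}.
\end{equation}
If $\alpha<\beta=0$, the first inequality also holds with $\|\cdot\|_{L^\infty,w}$ on the left.

Let $\tilde\Delta_j$ be a dyadic block with Gevrey symbol, supported in an annulus and equal to $1$ on the spectra of $\Delta_jg$ and $S_jf\Delta_jg$. The kernel $G_{j,t}$ of $AP_t\tilde\Delta_j$ satisfies, for $j\ge1$, $t\le T$ and $b\ge0$,
\begin{equation}\label{eq:kernel}
\int|G_{j,t}(x)|(1+2^j|x|)e^{b\sqrt{|x|}}dx\le C_b2^{2j}(1+2^{4j}t)^{-2}.
\end{equation}
To see this, convolve the kernels of $P_t$ and $A\tilde\Delta_j$ if $2^{4j}t\le1$, and those of $A^5P_t$ and $A^{-4}\tilde\Delta_j$ otherwise.

Finally, let $\alpha\in(-1,0)$ and $\lambda\ge1$. Cutting the Littlewood--Paley series of a distribution $a$ at frequency $\lambda$ gives
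\begin{equation}\label{eq:split}
a=b+\nabla\cdot\mathbf b,\qquad \|b\|_{L^\infty}\le C\lambda^{-\alpha}\|a\|_\alpha,\qquad \|\mathbf b\|_{L^\infty}\le C\lambda^{-1-\alpha}\|a\|_\alpha.
\end{equation}

\subsection{The enhanced noise}

\begin{defi}
An enhanced noise is a family $\Xi=(Z,W,Y,B,H,R_1,R_2,R_3)$ of continuous paths of tempered distributions on $[0,T]$, such that $(\partial_t+A^2)B=AW+H$. Its norm $\|\Xi\|_w$ is the supremum, over distinct $s,t\in[0,T]$, of
\begin{gather*}
\|Z(t)\|_{-\frac12-\kappa,w},\quad \|W(t)\|_{-1-\kappa,w},\quad \|Y(t)\|_{\frac12-\kappa,w},\quad \|B(t)\|_{1-\kappa,w},\quad \|H(t)\|_{0,w},\\
\|R_1(t)\|_{-\kappa,w},\quad \|R_2(t)\|_{-\kappa,w},\quad \|R_3(t)\|_{-\frac12-\kappa,w},\quad |t-s|^{-\frac1{16}}\|Y(t)-Y(s)\|_{L^\infty,w}.
\end{gather*}
It is called smooth, with constant $c_2\in\R$, if its components are continuous with values in $C_b^\infty(\R^d)$ and if $R_1=Y\circ Z$ and $R_2=B\circ W-c_2$.
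\end{defi}

The white noise $\xi$ is defined on $\R\times\R^d$. For an integer $L\ge20$, let $\xi_L$ be the periodic extension of its restriction to $\R\times[-L/2,L/2)^d$, and let $\xi_\infty=\xi$. For $\eps\in(0,1]$, let $\xi_{\eps,L}$ be the spatial convolution of $\xi_L$ with $\eps^{-d}\varrho(\cdot/\eps)$, where $\varrho$ is smooth, supported in the unit ball and has integral $1$.

Let $K$ be the fundamental solution of $\partial_t+A^2$, multiplied by a smooth function which is supported in the unit ball of $\R^{1+d}$ and equals $1$ near the origin. Then $(\partial_t+A^2)K=\delta_0+S$, with $S$ smooth and compactly supported. The symbol $*$ denotes space-time convolution. Omitting the indices $\eps$ and $L$, define $\Xi_{\eps,L}$ by
\begin{equation}\label{eq:objects}
\begin{gathered}
Z=\sqrt2\,K*\nabla\cdot\xi_{\eps,L},\qquad W=Z^2-c_{1,\eps},\qquad V=Z^3-3c_{1,\eps}Z,\\
B=AK*W,\qquad H=AS*W,\\
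Y=AK*V+Y_0,\qquad Y_0(t)=\int_0^tS*\bigl(\sqrt2\,\nabla\cdot\xi_{\eps,L}-AV\bigr)(s)\,ds,\\
R_1=Y\circ Z,\qquad R_2=B\circ W-c_{2,\eps},\qquad R_3=Y\circ W-3c_{2,\eps}Z+\tfrac13AY_0,
\end{gathered}
\end{equation}
where $c_{1,\eps}=\E[Z^2]$ and $c_{2,\eps}=\E[BW]$. The values at $x$ of the fields in the first three lines only depend on the noise within distance $3$ of $x$. In particular the two constants do not depend on $L$. The smooth term $Y_0$ compensates for the truncation of the kernel, so that
\begin{equation}\label{eq:ZY}
(\partial_t+A^2)(Z-Y)=\sqrt2\,\nabla\cdot\xi_{\eps,L}-A(V+AY_0).
\end{equation}

\begin{propo}\label{propo:noise}
Almost surely, the enhanced noises $\Xi_{\eps,L}$, $L\le\infty$, have limits $\Xi_{0,L}$ as $\eps\to0$, which do not depend on $\varrho$. There exists $\gamma\in(0,1)$ such that the following holds with $\nu=10^{-5}\gamma$. For each $\delta\in(0,\frac12]$ there is a random variable $\MM_\delta\ge1$, with finite moments of all orders, such that for all $\eps,\eps'\in[0,1]$ and $L<\infty$
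\begin{gather}
\|\Xi_{\eps,L}\|\le\MM_\delta L^\delta,\qquad \|\Xi_{\eps,L}-\Xi_{\eps',L}\|\le\MM_\delta L^\delta|\eps-\eps'|^\gamma,\label{eq:noise1}\\
\|\Xi_{\eps,\infty}\|_{\rho_\delta}\le\MM_\delta,\qquad \|\Xi_{\eps,\infty}-\Xi_{\eps',\infty}\|_{\rho_\delta}\le\MM_\delta|\eps-\eps'|^\gamma,\label{eq:noise2}\\
|c_{2,\eps}|+\sup_{t\le T}\|W_{\eps,L}(t)\|_{-1+\nu}\le\MM_\delta L^\delta\eps^{-4\nu}\qquad(\eps>0),\label{eq:noise3}\\
\|\Xi_{\eps,L}-\Xi_{\eps,\infty}\|_\omega\le\MM_\delta e^{-c\sqrt L}.\label{eq:noise4}
\end{gather}
\end{propo}

Proposition~\ref{propo:noise} is proved in Section~\ref{sec:noise}. The values of $\gamma$ and $\nu$ are fixed from now on.

\subsection{Notion of solution}

We look for solutions of the form $X=Z+y$ with $y=v-Y$. Given an enhanced noise, define
\begin{align*}
[ZY]&=Y\prec Z+Z\prec Y+R_1,\\
[ZY^2]&=Y^2\prec Z+Z\prec Y^2+(Y\circ Y)\circ Z+2\com(Y,Y,Z)+2YR_1.
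\end{align*}
By~\eqref{eq:para}, both have regularity $-\frac12-\kappa$. For a pair $\vv=(v,v^\sharp)$, set $\NN=3\,y\prec W+y^3+\mathcal R$, where
\begin{equation}\label{eq:R}
\begin{aligned}
\mathcal R={}&3\,W\prec y+3\,W\circ v^\sharp-9\com(y,B,W)-9yR_2-3R_3\\
&+3Zv^2-6[ZY]v+3[ZY^2]+\mu(Z+y).
\end{aligned}
\end{equation}
For $\tau\le T$, let $\nn{\vv}_{\tau,w}$ be the supremum, over $0<s<t\le\tau$ and $|\beta|\le\frac34$, of
\[
t^{\frac\beta4+\frac3{16}}\|v(t)\|_{\beta,w},\qquad t^{\frac3{16}}\|v(t)\|_{L^\infty,w},\qquad s^{\frac14}\frac{\|v(t)-v(s)\|_{L^\infty,w}}{(t-s)^{1/16}},\qquad t^{\frac{15}{32}}\|v^\sharp(t)\|_{\frac98,w}.
\]
All the weighted norms above have the form $\sup_xw(x)F(x)$, with a function $F\ge0$ which does not depend on $w$. We call $F(x)$ the \emph{local size} at $x$.

\begin{defi}\label{defi:sol}
A solution on $[0,\tau]$, driven by $\Xi$ and with initial value $v_0$, is a measurable pair $\vv$ such that $\nn{\vv}_{\tau,\rho_1}<\infty$ and
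\begin{equation}\label{eq:mild}
v(t)=P_tv_0-\J\NN(t),\qquad v^\sharp=v+3\,y\prec B.
\end{equation}
It is bounded if $\nn{\vv}_\tau<\infty$. It has subpolynomial growth if $\nn{\vv}_{\tau,\rho_\delta}<\infty$ for all $\delta>0$. A solution of~\eqref{eq:SPDE} is a process $X=Z-Y+v$, where $\vv$ is driven by $\Xi_{0,\infty}$ and $v_0=X_0-Z(0)+Y(0)$.
\end{defi}

If $\Xi$ is smooth, then inserting the expression of $v^\sharp$ in~\eqref{eq:R} gives $\NN=v^3+a_2v^2+a_1v+a_0$, with
\begin{equation}\label{eq:ai}
\begin{aligned}
a_2&=3(Z-Y),\qquad a_1=3W+9c_2-6[ZY]+3Y^2+\mu,\\
a_0&=-3(Y\prec W+W\prec Y+R_3)-9c_2Y+3[ZY^2]-Y^3+\mu(Z-Y).
\end{aligned}
\end{equation}
By repeated use of~\eqref{eq:smoothing}, a bounded solution is then of class $C^1$ in $t>0$ with values in $C_b^\infty(\R^d)$, and satisfies
\begin{equation}\label{eq:classical}
\partial_tv+A\bigl(Av+v^3+a_2v^2+a_1v+a_0\bigr)=0.
\end{equation}

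\section{Approximations and convergence results}\label{sec:main}

\subsection{The equation in infinite volume}

The first main result is global well-posedness.

\begin{theo}\label{theo:main}
Let $d\in\{2,3\}$, $\mu\in\R$ and $T\in(0,\infty)$. Almost surely, for every $X_0\in\Csp^{-3/4}$, equation~\eqref{eq:SPDE} has a unique solution $X$ on $[0,T]\times\R^d$ with subpolynomial growth. The map $X_0\mapsto X$ is continuous from $\Csp^{-3/4}$ to $L^\infty(0,T;\Csp^{-3/4})$.
\end{theo}

By uniqueness, the solutions for different values of $T$ agree and define a solution for all times. The space $\Csp^{-3/4}$ contains all bounded functions. It also contains almost every sample of a stationary random field whose local norms of regularity $-3/4$ have moments of all orders.

\subsection{Removal of the cutoffs}

Let $\chi$ be smooth, supported in $(-\frac12,\frac12)^d$ and equal to $1$ on $[-\frac14,\frac14]^d$, and let $X_0^L$ be the $L$-periodic extension of $\chi(\cdot/L)X_0$. For $\eps>0$ and $L<\infty$, let $X_{\eps,L}$ be the periodic mild solution, with initial value $X_0^L$, of
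\begin{equation}\label{eq:approx}
\partial_tX_{\eps,L}+A\bigl(AX_{\eps,L}+X_{\eps,L}^3+(\mu-3c_{1,\eps}+9c_{2,\eps})X_{\eps,L}\bigr)=\sqrt2\,\nabla\cdot\xi_{\eps,L}.
\end{equation}
Expanding the cube and using~\eqref{eq:ZY} shows that~\eqref{eq:approx} is equivalent to~\eqref{eq:classical} for $v=X_{\eps,L}-Z+Y$ and $\Xi=\Xi_{\eps,L}$. The second main result identifies $X$ without reference to Definition~\ref{defi:sol}.

\begin{theo}\label{theo:conv}
There exist $q\in\N$ and $c>0$ such that almost surely, for every $X_0\in\Csp^{-3/4}$, the following holds. For all sufficiently small $\delta>0$, with a deterministic constant $C_\delta$,
\begin{equation}\label{eq:moments}
\sup_{\eps,L}\ \sup_{t\le T}\|X_{\eps,L}(t)\|_{-\frac34,\rho_{q\delta}}\le C_\delta\bigl(\MM_\delta+\|X_0\|_{-\frac34,\rho_\delta}\bigr)^{2q}.
\end{equation}
Moreover, there is $C(\xi,X_0)<\infty$ such that for all $\eps\in(0,1]$ and $L\ge20$
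\begin{equation}\label{eq:error}
\sup_{t\le T}\|X_{\eps,L}(t)-X(t)\|_{-\frac34,\omega}\le C(\xi,X_0)\bigl(\eps^{\frac\gamma2}+e^{-c\sqrt L}\bigr).
\end{equation}
\end{theo}

In particular, the limit does not depend on $\varrho$ or $\chi$. For deterministic $X_0$, it is adapted to the noise, and~\eqref{eq:moments} gives moment bounds which are uniform in both cutoffs.

Both theorems are proved in Section~\ref{sec:limit}, along the following lines. On the torus of side $L$ the data have size $L^\delta$, so the solution has size $L^{q\delta}$ by Theorem~\ref{theo:apriori}. The data on two successive tori differ by $e^{-c\sqrt L}$ in the weighted norm. By Proposition~\ref{propo:stab}, the dynamics amplifies this difference by a factor at most $\exp(CL^{40q\delta})$. For small $\delta$, the differences are therefore summable.

\section{Local well-posedness and stability}\label{sec:local}

This section and the next one are deterministic. The system~\eqref{eq:mild} can be written as
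\[
\vv=(P_\cdot v_0,P_\cdot v_0)+\Phi(\vv,\Xi),\qquad \Phi(\vv,\Xi)=\bigl(-\J\NN,\,-\J\NN+3\,y\prec B\bigr).
\]
By~\eqref{eq:smoothing}, one has $\nn{(P_\cdot v_0,P_\cdot v_0)}_{\tau,w}\le C\|v_0\|_{-3/4,w}$.

\begin{lemma}\label{lem:Phi}
Let $\delta\in[0,1]$, $w\in\{1,\omega\}$, $\tau\le T$ and $M\ge1$. If the norms of $\vv,\vv',\Xi,\Xi'$ with weight $\rho_\delta$ are at most $M$, then
\[
\nn{\Phi(\vv,\Xi)-\Phi(\vv',\Xi')}_{\tau,w\rho_\delta^2}\le C\tau^{\frac1{20}}M^2\bigl(\nn{\vv-\vv'}_{\tau,w}+\|\Xi-\Xi'\|_w\bigr).
\]
\end{lemma}

\begin{proof}
The map $\Phi$ is a sum of multilinear terms of degree $1$, $2$ or $3$ in $(\vv,\Xi)$. It suffices to bound each term by $C\tau^{1/20}$ when its arguments have norm one, the weight of the result being the product of the weights of the arguments. Weights are omitted from the notation.

Assume that $\|F(s)\|_{-a}\le s^{-b/4}$, with $a\ge0$ and $b\in[0,4)$. For $-\frac34\le\beta<2-a$, the inequality~\eqref{eq:smoothing} gives
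\begin{equation}\label{eq:duhamel}
\|\J F(t)\|_\beta\le C\int_0^t(t-s)^{-\frac{2+a+\beta}4}s^{-\frac b4}ds\le Ct^{-\frac\beta4-\frac3{16}}\,t^{\frac14(\frac{11}4-a-b)}.
\end{equation}
For $\beta=0$ the same bound holds in $L^\infty$. If $a<\frac74$, the increments in time satisfy
\[
\|\J F(t)-\J F(s)\|_{L^\infty}\le C(t-s)^{\frac1{16}}\Bigl(\|\J F(s)\|_{\frac14}+\int_s^t(t-r)^{-\frac{2+a+1/4}4}r^{-\frac b4}dr\Bigr),
\]
and both terms are covered by~\eqref{eq:duhamel} with $\beta=\frac14$.

By~\eqref{eq:para}, the assumption on $F$ holds up to a constant with
\[
(a,b)=(1+\kappa,\tfrac34)\ \text{ for }y\prec W,\qquad (0,\tfrac94)\ \text{ for }y^3,\qquad (\tfrac12+2\kappa,2+2\kappa)\ \text{ for }\mathcal R.
\]
Indeed, the least regular term of $\mathcal R$ is $W\prec y$. The most singular one at $s=0$ is $Zv^2$, which is bounded by $C\|v\|_{L^\infty}\|v\|_{1/2+2\kappa}$. In the three cases $\frac14(\frac{11}4-a-b)\ge\frac1{20}$. This settles the first component of $\Phi$. Choosing $\beta=\frac98$, it also settles the contributions of $y^3$ and $\mathcal R$ to the second component.

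The rest of the second component is $3\,y\prec(B-\J W)-3D$, where $D=\J(y\prec W)-y\prec\J W$. Since $(B-\J W)(t)=P_tB(0)+\int_0^tP_{t-s}H(s)ds$, one has
\[
\|y\prec(B-\J W)(t)\|_{\frac98}\le Ct^{-\frac3{16}-\frac14(\frac18+\kappa)}\le Ct^{-\frac14}.
\]
Next, $D=\sum_{j\ge1}D_j$, where
\[
D_j(t,x)=\int_0^t\!\!\int G_{j,t-s}(x-x')\bigl(S_jy(s,x')-S_jy(t,x)\bigr)\Delta_jW(s,x')\,dx'ds
\]
has its spectrum in an annulus of size $2^j$. The increment of $S_jy$ is at most $Cs^{-1/4}(|x-x'|^{1/4}+(t-s)^{1/16})$. Moving the weights from $x'$ to $x$ costs a factor $Ce^{C\sqrt{|x-x'|}}$. Therefore~\eqref{eq:kernel} gives
\[
\|D_j(t)\|_{L^\infty}\le C2^{-j(\frac54-\kappa)}\int_0^t2^{4j}\bigl(1+2^{4j}(t-s)\bigr)^{-\frac{31}{16}}s^{-\frac14}ds\le C2^{-j(\frac54-\kappa)}t^{-\frac14}.
\]
Hence $\|D(t)\|_{9/8}\le Ct^{-1/4}$. As $\frac{15}{32}-\frac14\ge\frac1{20}$, the lemma follows.
\end{proof}

If $\vv$ is a solution, then $\vv^s=\vv(s+\cdot)$ is a solution driven by $\Xi(s+\cdot)$, with initial value $v(s)$. The shift does not increase the norms. Conversely, covering $[0,T]$ by overlapping intervals of length $\tau$, which are always truncated at $T$, one has
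\begin{equation}\label{eq:glue}
\nn{\vv}_{T,w}\le C\tau^{-1}\sup_{0\le s<T}\nn{\vv^s}_{\tau,w}.
\end{equation}

\begin{propo}\label{propo:stab}
Let $\delta\in[0,1]$ and $M,R\ge1$. Let $\vv,\vv'$ be solutions on $[0,T]$ driven by $\Xi,\Xi'$, and assume that these four objects have norm at most $M$ with weight $\rho_\delta$. Then
\[
\nn{\vv-\vv'}_{T,\omega}\le\exp\bigl(C(MR^\delta)^{40}\bigr)\Bigl(\|v_0-v_0'\|_{-\frac34,\omega}+\|\Xi-\Xi'\|_\omega+e^{-\sqrt R/2}\Bigr).
\]
In particular, if $\delta\le\frac1{100}$, $\Xi=\Xi'$ and $v_0=v_0'$, then $\vv=\vv'$.
\end{propo}

\begin{proof}
Let $\mathbf u=\vv-\vv'$ and $w=\omega\rho_\delta^2$. Considering separately $|x|\le R$ and $|x|>R$, one has
\begin{equation}\label{eq:twozones}
\nn{\mathbf u^s}_{\tau,\omega}\le CR^{2\delta}\nn{\mathbf u^s}_{\tau,w}+CMe^{-\sqrt R/2}.
\end{equation}
Insert this in Lemma~\ref{lem:Phi} and choose $\tau=c(MR^\delta)^{-40}$, with $c$ so small that the term $\nn{\mathbf u^s}_{\tau,w}$ is absorbed. For all $s$, this gives
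\[
\nn{\mathbf u^s}_{\tau,w}\le C\Bigl(\|v(s)-v'(s)\|_{-\frac34,w}+\|\Xi-\Xi'\|_\omega+Me^{-\sqrt R/2}\Bigr).
\]
Iterate at most $T/\tau+1$ times, then use~\eqref{eq:twozones} and~\eqref{eq:glue}. The polynomial factors are absorbed by the exponential. For uniqueness, let $R\to\infty$ and note that $40\delta<\frac12$.
\end{proof}

Since $\Phi(0,0)=0$, Lemma~\ref{lem:Phi} with $\delta=0$ and $w=1$ provides a contraction on a ball of radius $CM$. This gives the following result.

\begin{propo}\label{propo:local}
Let $M\ge1$ and $\tau(M)=\min(T,cM^{-40})$. If $\|\Xi\|\le M$ and $\|v_0\|_{-3/4}\le M$, there is a unique bounded solution on $[0,\tau(M)]$, and $\nn{\vv}_{\tau(M)}\le CM$. If $\vv'$ has the same initial value and is driven by $\Xi'$ with $\|\Xi'\|\le M$, then $\nn{\vv-\vv'}_{\tau(M)}\le\|\Xi-\Xi'\|$.
\end{propo}

\section{Volume-independent bounds}\label{sec:apriori}

\subsection{Statement of the a priori estimate}

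\begin{theo}\label{theo:apriori}
There exists $\Lambda_0\ge1$ with the following property. Let $M\ge1$ and $\Lambda\ge\max(\Lambda_0,M^{100})$. Assume that $\|\Xi\|\le M$ and $\|v_0\|_{-3/4}\le M$, and that there is a smooth enhanced noise $\Xi'$, with constant $c_2'$, such that
\begin{equation}\label{eq:hyp}
\|\Xi'\|\le M,\qquad \|\Xi-\Xi'\|\le\Lambda^{-1400},\qquad |c_2'|+\sup_{t\le T}\|W'(t)\|_{-1+\nu}\le\Lambda^{\frac1{10}}.
\end{equation}
Then the bounded solution driven by $\Xi$ exists on $[0,T]$, and $\nn{\vv}_T\le C\Lambda^{246}$.
\end{theo}

Neither periodicity nor decay is assumed. The last two conditions in~\eqref{eq:hyp} are compatible because the mollified noise converges at a polynomial rate, whereas the quantities in~\eqref{eq:noise3} diverge much more slowly.

\subsection{Auxiliary results}

Given $\Lambda\ge1$, introduce two lengths and a time,
\[
\ell=\Lambda^6,\qquad r=\Lambda^5,\qquad h=\Lambda^{-1100}.
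\]
For $z\in\R^d$, let $\theta_z$ be the probability density proportional to $\exp\bigl(-\sqrt{1+|x-z|^2/\ell^2}\bigr)$, and let $|\cdot|_{p,z}$ be the norm of $L^p(\theta_zdx)$. The next lemma contains the $H^{-1}$ estimate on which the article rests.

\begin{lemma}\label{lem:energy}
The following holds for all sufficiently large $\Lambda$. Let $0\le s_0\le t-h$ and $t\le T$. Let $v:[s_0,t]\to C_b^\infty(\R^d)$ be right-continuous and piecewise $C^1$, with finitely many jumps whose $L^\infty$ norms add up to at most $\Lambda^{-1111}$. Assume that $v$ solves~\eqref{eq:classical} between the jumps, that $\|v(s_0)\|_{W^{1,\infty}}\le\Lambda^{1/2}$, and that at all times
\[
\|a_2\|_{-\frac34}+\|a_1\|_{-1+\nu}+\|a_0\|_{-1+\nu}\le\Lambda^{\frac18},\qquad \sup_z|v|_{4,z}\le2\Lambda.
\]
Then for all $z\in\R^d$
\[
\frac1h\int_{t-h}^t|v(\sigma)|_{4,z}^4\,d\sigma\le\Bigl(\frac\Lambda2\Bigr)^4.
\]
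\end{lemma}

\begin{proof}
Fix $z$, and write $\theta=\theta_z=\vartheta^2$ and $|\cdot|_p=|\cdot|_{p,z}$. One has
\begin{equation}\label{eq:theta}
|\nabla^n\vartheta|\le C_n\ell^{-n}\vartheta,\qquad \theta(x)\le e^{|x-x'|/\ell}\theta(x').
\end{equation}
Define
\[
E(\sigma)=\Lambda^4+\frac12|\nabla v(\sigma)|_2^2+\frac14|v(\sigma)|_4^4,\qquad \bar E(s)=\frac1{t-s}\int_s^tE(\sigma)\,d\sigma.
\]
In Steps 1 to 3, the time $s\in[s_0,t-h]$ is fixed and $\sigma\in[s,t]$. Set
\[
\eta=v(\sigma)-v(s),\qquad \EE=E(\sigma)+E(s)+\bar E(s).
\]
Then $\EE\ge\Lambda^4$, $\sup_{z'}|\eta|_{4,z'}\le4\Lambda$ and $|\nabla\eta|_2\le C\EE^{1/2}$.

$\bullet$ Step 1: the lower order terms. Apply~\eqref{eq:split} to $a_2$ with $\lambda=\Lambda$, and to $a_1$ and $a_0$ with $\lambda=1$. This gives $a_i=b_i+\nabla\cdot\mathbf b_i$, with $\|b_i\|_{L^\infty}\le C\Lambda^{23/8-i}$ and $\|\mathbf b_i\|_{L^\infty}\le C\Lambda^{15/8-i}$. Therefore $g=\sum_{i=0}^2a_iv^i$ equals $g_0+\nabla\cdot\mathbf g$, where
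\[
g_0=\sum_i\bigl(b_iv^i-\mathbf b_i\cdot\nabla(v^i)\bigr),\qquad \mathbf g=\sum_i\mathbf b_iv^i.
\]
By H\"older's inequality,
\begin{equation}\label{eq:g}
|g_0|_{\frac43}\le C\Lambda^{\frac78}E(\sigma)^{\frac12},\qquad |\mathbf g|_2\le C\Lambda^{\frac{15}8}.
\end{equation}
The equation reads $\partial_\sigma\eta=-Am$ with $m=Av+v^3+g$. One has $m=m_0+\nabla\cdot\mathbf m$, where $m_0=v^3+g_0$ and $\mathbf m=\mathbf g-\nabla v$ satisfy
\begin{equation}\label{eq:m}
|m_0|_{\frac43}\le CE(\sigma)^{\frac34},\qquad |\mathbf m|_2\le CE(\sigma)^{\frac12}.
\end{equation}
These bounds will be used through the inequality
\begin{equation}\label{eq:dual}
\Bigl|\int\theta\,(f_0+\nabla\cdot\mathbf f)\,\varphi\Bigr|\le|f_0|_{\frac43}|\varphi|_4+C|\mathbf f|_2\bigl(|\nabla\varphi|_2+|\varphi|_2\bigr).
\end{equation}

$\bullet$ Step 2: the localized $H^{-1}$ norm. The operator $\mathcal G=\int_0^{r^2}e^{-\lambda A}d\lambda$ is self-adjoint on $L^2(\R^d)$, with $0\le\mathcal G\le r^2$ and $A\mathcal G=I-e^{-r^2A}$. Set
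\[
U=\mathcal G(\vartheta\eta),\qquad Q(\sigma)=\int\vartheta\eta\,U\ge0.
\]
Then $Q(s)=0$, and between the jumps
\begin{equation}\label{eq:dQ}
\frac12\frac{dQ}{d\sigma}=-\int m\,A(\vartheta U)=-\int\theta\,m\,(\eta-\phi_1-\phi_2),
\end{equation}
where
\[
\phi_1=\vartheta^{-1}e^{-r^2A}(\vartheta\eta),\qquad \phi_2=\vartheta^{-2}\bigl(2\nabla\vartheta\cdot\nabla U-(A\vartheta)U\bigr).
\]
We claim that for $i=1,2$
\begin{equation}\label{eq:phi}
|\phi_i|_4\le C\Lambda^{-1}\EE^{\frac14},\qquad |\nabla\phi_i|_2\le C\Lambda^{-1}\EE^{\frac12}.
\end{equation}

By~\eqref{eq:theta} and Young's inequality, the operator $f\mapsto\vartheta^{-1}\nabla^ne^{-\lambda A}(\vartheta f)$ has norm at most $C\lambda^{-n/2}$ on $L^p(\theta dx)$ when $\lambda\le\ell^2$. Hence
\[
|\vartheta^{-1}U|_p\le Cr^2|\eta|_p,\qquad |\vartheta^{-1}\nabla U|_p\le Cr|\eta|_p,\qquad |\vartheta^{-1}\nabla^2U|_2\le Cr\bigl(|\nabla\eta|_2+|\eta|_2\bigr).
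\]
Since $r/\ell=\Lambda^{-1}$, this proves~\eqref{eq:phi} for $\phi_2$. The same operator bound gives $|\nabla\phi_1|_2\le Cr^{-1}|\eta|_2$, which is the second inequality for $\phi_1$.

The first inequality for $\phi_1$ relies on the conservation law. Write $\phi_1(x)=\int k_x\eta$, where
\[
|\nabla^nk_x(x')|\le C_nr^{-d-n}e^{-2|x-x'|/r}.
\]
In particular $|k_x|\le C(\ell/r)^d\theta_x$, so that $|\phi_1(x)|\le C(\ell/r)^{d/4}|\eta|_{4,x}\le C\Lambda^2$. Moreover, between the jumps,
\[
\partial_\sigma\phi_1(x)=-\int(Ak_x)\,m_0+\int\nabla Ak_x\cdot\mathbf m.
\]
Integrate in time and against $\theta(x)dx$. Using~\eqref{eq:theta}, \eqref{eq:m} and the bound on the jumps, one finds
\[
|\phi_1|_1\le Cr^{-2}\int_s^tE+C\Lambda^{-1111}\le C\Lambda^{-10}\bar E(s).
\]
Therefore $|\phi_1|_4^4\le\|\phi_1\|_{L^\infty}^3|\phi_1|_1\le C\Lambda^{-4}\EE$, and~\eqref{eq:phi} is proved.

$\bullet$ Step 3: the dissipation. By convexity,
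\[
\int\theta\,(Av+v^3)\,\eta=\int\theta\,(\nabla v\cdot\nabla\eta+v^3\eta)+\int\eta\,\nabla\theta\cdot\nabla v\ge E(\sigma)-E(s)-C\ell^{-1}\EE.
\]
By~\eqref{eq:g} and~\eqref{eq:dual}, $|\int\theta g\eta|\le C\Lambda^{15/8}\EE^{1/2}\le C\Lambda^{-1/8}\EE$. By~\eqref{eq:m}, \eqref{eq:dual} and~\eqref{eq:phi}, $|\int\theta m\phi_i|\le C\Lambda^{-1}\EE$. Thus~\eqref{eq:dQ} becomes
\[
\frac12\frac{dQ}{d\sigma}+E(\sigma)-E(s)\le C\Lambda^{-\frac18}\EE.
\]
The jumps of $Q$ add up to at most $8r^2\Lambda\cdot\Lambda^{-1111}=8h\le8(t-s)$. Integrate over $[s,t]$, use $Q(t)\ge0=Q(s)$ and divide by $t-s$. This gives
\[
\bar E(s)-E(s)\le C\Lambda^{-\frac18}\bigl(\bar E(s)+E(s)\bigr).
\]
Distinguishing the cases $E(s)\le\bar E(s)$ and $E(s)>\bar E(s)$, one obtains
\begin{equation}\label{eq:key}
\bar E(s)-E(s)\le\zeta\,\bar E(s)\quad\text{for all }s\in[s_0,t-h],\qquad \zeta=C\Lambda^{-\frac18}.
\end{equation}

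$\bullet$ Step 4: conclusion. The function $\bar E$ is Lipschitz continuous on $[s_0,t-h]$, and $\bar E'(s)=(\bar E(s)-E(s))/(t-s)$ almost everywhere. By~\eqref{eq:key}, $\bar E'(s)\le\zeta\bar E(s)/(t-s)$ and $(1-\zeta)\bar E(s_0)\le E(s_0)\le\Lambda^4+\Lambda^2$. Consequently
\[
\bar E(t-h)\le\Bigl(\frac Th\Bigr)^\zeta\,\frac{\Lambda^4+\Lambda^2}{1-\zeta}.
\]
Since $\zeta\log(T/h)\to0$ as $\Lambda\to\infty$, the right-hand side is at most $(1+\frac1{64})\Lambda^4$ for large $\Lambda$. Subtracting $\Lambda^4$ and multiplying by $4$ gives the result.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:apriori}}

\begin{proof}
Throughout, $\Lambda_0$ is taken large enough to absorb constants. Let $\tau_0=\tau(M)$ and $s_0=\tau_0/2$. One may assume that $\tau_0<T$. On the maximal interval of existence, the function
\[
N(t)=\sup_z|v(t)|_{4,z}
\]
is continuous for $t>0$. By Proposition~\ref{propo:local}, $\|v\|_{-3/4}\le CM$ on $[0,\tau_0]$, and $N\le CMs_0^{-3/16}\le\Lambda/2$ on $[s_0,\tau_0]$. Since $d\le3$, H\"older's inequality applied to the kernels of the blocks $\Delta_j$ gives
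\[
\|v(t)\|_{-\frac34}\le C\sup_z\|v(t)\|_{L^4(z+[0,1]^d)}\le C\ell^{\frac34}N(t).
\]
Hence $\|v\|_{-3/4}\le\Lambda^6$ as long as $N\le\Lambda$. If $N$ never reaches $\Lambda$ after time $s_0$, then Proposition~\ref{propo:local} extends the solution to $[0,T]$, and~\eqref{eq:glue} gives $\nn{\vv}_T\le C\tau(\Lambda^6)^{-1}\Lambda^6\le C\Lambda^{246}$.

Assume for contradiction that there is a first time $t>\tau_0$ such that $N(t)=\Lambda$. We approximate $v$ on $[s_0,t]$ by a function $\tilde v$ to which Lemma~\ref{lem:energy} applies. Let $\Delta t=\Lambda^{-241}$, so that $2\Delta t\le\min(s_0,\tau(\Lambda^6))$, and let $t_n=\tau_0+n\Delta t$ for $n\ge-1$.
\begin{itemize}
\item On $[s_0,t_0)$, let $\tilde v$ be the solution driven by $\Xi'$ which starts from $v_0$ at time $0$.
\item On $[t_n,t_{n+1})\cap[s_0,t]$, for $n\ge0$, let $\tilde v$ be the solution driven by $\Xi'$ which starts from $v(t_{n-1})$ at time $t_{n-1}$.
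\end{itemize}
These solutions exist by Proposition~\ref{propo:local}. Each of them is used only after it has run for a time $\Delta t$, so the same proposition gives
\begin{equation}\label{eq:close}
\sup_{[s_0,t]}\|\tilde v-v\|_{L^\infty}\le(\Delta t)^{-\frac3{16}}\|\Xi-\Xi'\|\le\Lambda^{-1354}.
\end{equation}

Let us check the assumptions of Lemma~\ref{lem:energy}. By~\eqref{eq:close}, $\sup_z|\tilde v|_{4,z}\le2\Lambda$. Since $v$ is continuous, the jumps of $\tilde v$ add up to at most $2(T\Lambda^{241}+1)\Lambda^{-1354}\le\Lambda^{-1111}$. Between the jumps $\tilde v$ solves~\eqref{eq:classical}, with the coefficients~\eqref{eq:ai} built from $\Xi'$. By~\eqref{eq:para} and~\eqref{eq:hyp}, they satisfy
\[
\|a_2\|_{-\frac34}+\|a_1\|_{-1+\nu}+\|a_0\|_{-1+\nu}\le C\bigl(M^3+M\Lambda^{\frac1{10}}\bigr)\le\Lambda^{\frac18}.
\]
Finally, apply~\eqref{eq:duhamel} with $\beta=1+\frac\nu2$ to the mild formulation of the first piece. By~\eqref{eq:hyp}, one can now take $a=1-\nu$ for the paraproduct with $W'$. This yields
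\[
\|\tilde v(s_0)\|_{W^{1,\infty}}\le C\|\tilde v(s_0)\|_{1+\frac\nu2}\le Cs_0^{-\frac12}M^3\Lambda^{\frac1{10}}\le CM^{23}\Lambda^{\frac1{10}}\le\Lambda^{\frac12}.
\]

By Lemma~\ref{lem:energy}, for every $z$ there exists $\sigma\in[t-h,t]$ such that $|\tilde v(\sigma)|_{4,z}\le\Lambda/2$. Proposition~\ref{propo:local}, applied from time $t-2\Delta t$, gives
\[
\|v(t)-v(\sigma)\|_{L^\infty}\le C\Lambda^6(\Delta t)^{-\frac14}h^{\frac1{16}}=C\Lambda^{-\frac52}.
\]
Together with~\eqref{eq:close}, this shows that $N(t)\le\Lambda/2+1<\Lambda$, which is a contradiction.
\end{proof}

\section{The infinite-volume limit}\label{sec:limit}

\begin{proof}[Proof of Theorems~\ref{theo:main} and~\ref{theo:conv}]
We work on an event of probability one on which Proposition~\ref{propo:noise} holds along a sequence $\delta\to0$, hence for all $\delta$. Let $q=24600$, $\delta\le1/(160q)$ and
\[
M=\MM_\delta+\|X_0\|_{-\frac34,\rho_\delta}.
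\]
Steps 1 to 3 are uniform in $\eps\in[0,1]$.

$\bullet$ Step 1: bounds on a torus. For $L<\infty$, let $\vv_{\eps,L}$ be the bounded solution driven by $\Xi_{\eps,L}$, with initial value $X_0^L-Z_{\eps,L}(0)+Y_{\eps,L}(0)$. It is periodic by uniqueness. The norm of the initial value and the prefactors in~\eqref{eq:noise1} and~\eqref{eq:noise3} are at most $M_L=CML^\delta$. Set
\[
\Lambda=\max(\Lambda_0,M_L^{100}),\qquad \eps'=\max(\eps,\Lambda^{-1401/\gamma}),\qquad \Xi'=\Xi_{\eps',L}.
\]
Then $\|\Xi_{\eps,L}-\Xi'\|\le M_L\Lambda^{-1401}\le\Lambda^{-1400}$. Since $\nu=10^{-5}\gamma$, one also has $M_L(\eps')^{-4\nu}\le\Lambda^{0.01+0.06}$. Thus~\eqref{eq:hyp} holds, and Theorem~\ref{theo:apriori} gives
\begin{equation}\label{eq:torus}
\nn{\vv_{\eps,L}}_T\le C(ML^\delta)^q.
\end{equation}

$\bullet$ Step 2: comparison of tori. The distribution $X_0^L-X_0$ vanishes on $\{|x|<L/4\}$. Apply Proposition~\ref{propo:stab} with weight $\rho_0=1$ and $R\to\infty$. By~\eqref{eq:vanish}, \eqref{eq:noise4} and~\eqref{eq:torus}, and since $40q\delta\le\frac14$,
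\[
\nn{\vv_{\eps,L+1}-\vv_{\eps,L}}_{T,\omega}\le\exp\bigl(CM^{40q}L^{\frac14}-c\sqrt L\bigr).
\]
Let $L_0=CM^{160q}$ with $C$ large. By summation, there is $c_0>0$ such that
\begin{equation}\label{eq:cauchy}
\nn{\vv_{\eps,L'}-\vv_{\eps,L}}_{T,\omega}\le Ce^{-c_0\sqrt L}\qquad\text{for }L'\ge L\ge L_0.
\end{equation}

$\bullet$ Step 3: growth at infinity and existence. Given $x\in\R^d$, let $L(x)=\lceil\max(L_0,|x|/c_0^2)\rceil$. If $L\le L(x)$, bound the local size of $\vv_{\eps,L}$ at $x$ by~\eqref{eq:torus}. If $L>L(x)$, then by~\eqref{eq:cauchy} it exceeds the local size of $\vv_{\eps,L(x)}$ by at most $Ce^{\sqrt{|x|}-c_0\sqrt{L(x)}}\le C$. In both cases it is at most $C(ML(x)^\delta)^q$. Hence
\begin{equation}\label{eq:growth}
\sup_L\nn{\vv_{\eps,L}}_{T,\rho_{q\delta}}\le CM^{2q}.
\end{equation}
Similarly $\sup_L\|\Xi_{\eps,L}\|_{\rho_\delta}\le CM$: with the constant $c$ of~\eqref{eq:noise4}, use~\eqref{eq:noise1} for $|x|\ge c^2L$, and~\eqref{eq:noise2} and~\eqref{eq:noise4} for $|x|<c^2L$. This proves~\eqref{eq:moments}.

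By~\eqref{eq:cauchy} and~\eqref{eq:growth}, the sequence $(\vv_{\eps,L})_L$ is a Cauchy sequence for the weight $\rho_{2q\delta}$. Its limit $\vv_{\eps,\infty}$ satisfies~\eqref{eq:growth} and~\eqref{eq:cauchy} with $L'=\infty$. Since $\delta$ is arbitrarily small, the limit has subpolynomial growth. Lemma~\ref{lem:Phi} with $w=\omega$ allows one to pass to the limit in~\eqref{eq:mild}. Therefore $\vv_{\eps,\infty}$ is a solution driven by $\Xi_{\eps,\infty}$, with initial value $X_0-Z_{\eps,\infty}(0)+Y_{\eps,\infty}(0)$. For $\eps=0$, this is the existence statement of Theorem~\ref{theo:main}.

$\bullet$ Step 4: uniqueness and continuity. Uniqueness follows from Proposition~\ref{propo:stab}. Let $X_0^n\to X_0$ in $\Csp^{-3/4}$. By~\eqref{eq:growth}, the corresponding solutions are bounded for each polynomial weight. Apply Proposition~\ref{propo:stab} with weight $\rho_{1/100}$, and let $n\to\infty$, then $R\to\infty$. The solutions converge for the weight $\omega$, hence by boundedness for each polynomial weight. This finishes the proof of Theorem~\ref{theo:main}.

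$\bullet$ Step 5: removal of the mollifier. Apply Proposition~\ref{propo:stab} with weight $\rho_{1/100}$ and $R=4\log^2(2/\eps)$. By~\eqref{eq:noise2}, with constants depending on $\xi$ and $X_0$,
\[
\nn{\vv_{\eps,\infty}-\vv_{0,\infty}}_{T,\omega}\le C\exp\bigl(C\log^{\frac45}(2/\eps)\bigr)\,\eps^\gamma\le C\eps^{\frac\gamma2}.
\]
Combined with~\eqref{eq:cauchy}, \eqref{eq:noise2} and~\eqref{eq:noise4}, this gives~\eqref{eq:error} for $L\ge L_0$. The finitely many other values of $L$ are covered by~\eqref{eq:moments}, after increasing the constant.
\end{proof}

\section{Proof of Proposition~\ref{propo:noise}}\label{sec:noise}

We use the Wiener chaos method of~\cite{MWX17}, in space-time Fourier variables $p=(p_0,k)$. Set $\jb{k}=1+|k|$ and $\jb{p}=\jb{k}+|p_0|^{1/4}$. Frequency integrals are taken with respect to the Plancherel measure. For $L<\infty$, integrals in $k$ are thus Riemann sums. The upper bounds below vary by at most a constant factor on unit cubes, so they hold uniformly in $L\le\infty$. We write $\lesssim$ for an inequality up to such a uniform constant.

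The function $\hat K$ is smooth and $(ip_0+|k|^4)\hat K=1+\hat S$. Therefore the symbol $\iota(p)=|k|^2\hat K(p)$ of $AK*$ and the spectral density $s(p)=2|k|^2|\hat K(p)\hat\varrho(\eps k)|^2$ of $Z$ satisfy
\begin{equation}\label{eq:symbols}
|\iota|\lesssim\jb{p}^{-2},\qquad |\nabla_k\iota|\lesssim\jb{p}^{-3},\qquad |\partial_{p_0}\iota|\lesssim\jb{p}^{-6},\qquad s\lesssim\jb{p}^{-6}.
\end{equation}
We repeatedly use the elementary inequality $\jb{\cdot}^{-a}*\jb{\cdot}^{-b}\lesssim\jb{\cdot}^{D-a-b}$, valid for $a,b<D<a+b$. Here $D=d$ in the variable $k$, and $D=d+4$ in the variable $p$.

\begin{proof}
In Steps 1 to 3, let $d=3$.

$\bullet$ Step 1: Wick powers. One has $s^{*n}(p)\lesssim\jb{p}^{n-7}$ for $n\le3$. Hence
\begin{equation}\label{eq:equaltime}
\int s^{*n}dp_0\lesssim\jb{k}^{n-3}\quad(n=1,2),\qquad \int|\iota|^2s^{*n}dp_0\lesssim\jb{k}^{n-7}\quad(n=2,3).
\end{equation}
The spectral densities of $W$ and $V$ are $2s^{*2}$ and $6s^{*3}$. Thus $\E[|\Delta_jF(t,x)|^2]\lesssim2^{-2j\alpha}$, with $\alpha=-\frac12,-1,1,\frac12$ for $F=Z,W,B,AK*V$ respectively. The density of $AK*V$ is $\lesssim\jb{p}^{-8}$, so its time increments have variance $\lesssim|t-t'|^{1/4}$.

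The densities of $H$ and $\partial_tY_0$ decay faster than any power. These fields are therefore smooth, and the contributions of $Y_0$ to $R_1$ and $R_3$ are controlled by~\eqref{eq:para}.

$\bullet$ Step 2: resonant products. Consider the resonant product of $AK*$ applied to the $a$-th Wick power of $Z$ with the $b$-th Wick power, for $(a,b)=(3,1),(2,2),(3,2)$. By Wick's formula, it is a sum of terms with $n$ contractions, with coefficients $n!\binom an\binom bn$. Let $p$ and $p'$ be the total frequencies of the uncontracted factors on the two sides, and set
\[
\psi(k,k')=\sum_{|i-j|\le1}\chi_i(k)\chi_j(k'),\qquad \Gamma_n(p,p')=\int s^{*n}(u)\,\iota(p+u)\,\psi(k+l,k'-l)\,du,
\]
where $u=(u_0,l)$ and $s^{*0}=\delta_0$. The variance of the $j$-th block of the $n$-th term is at most a constant times
\[
I_n=\iint\chi_j(k+k')^2\,|\Gamma_n(p,p')|^2\,s^{*(a-n)}(p)\,s^{*(b-n)}(p')\,dp\,dp'.
\]
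In these integrals, $\jb{k+l}$ and $\jb{k'-l}$ are comparable and $\gtrsim2^j$.

For $n=0$, \eqref{eq:equaltime} gives
\[
I_0\lesssim2^{3j}\int_{\jb{k}\gtrsim2^j}\jb{k}^{a+b-10}dk\lesssim2^{j(a+b-4)}.
\]

For $n=1$, one has
\[
|\Gamma_1|\lesssim\int_{\jb{k+l}\gtrsim2^j}\jb{l}^{-2}\jb{k+l}^{-2}dl\lesssim(2^j+|k|)^{-1}.
\]
If $b=1$, then $p'=0$ and $I_1\lesssim\int\chi_j(k)^2\jb{k}^{-3}dk\lesssim1$. If $b=2$, then
\[
I_1\lesssim2^{j(a-4)}\iint\chi_j(k+k')^2\jb{k}^{-2}\jb{k'}^{-2}dk\,dk'\lesssim2^{j(a-2)}.
\]
In both cases $I_1\lesssim2^{j(a+b-4)}$.

For $n=2$, one has $b=2$ and $p'=0$. Since $\psi(l,-l)=1$, one has $c_{2,\eps}=2\Gamma_2(0,0)$, so this term cancels in $R_2$. In $R_3$, subtracting $3c_{2,\eps}Z$ replaces $6\Gamma_2(p,0)$ by $6(\Gamma_2(p,0)-\Gamma_2(0,0))$. Estimate the two integrands separately for $|l|\le C\jb{p}$. Elsewhere use the mean value theorem, \eqref{eq:symbols} and $|\nabla\psi|\lesssim\jb{l}^{-1}$. This gives
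\begin{align*}
|\Gamma_2(p,0)-\Gamma_2(0,0)|&\lesssim\int_{|l|\le C\jb{p}}\jb{l}^{-1}\bigl(\jb{k+l}^{-2}+\jb{l}^{-2}\bigr)dl+\jb{p}\int_{|l|>C\jb{p}}\jb{l}^{-4}dl\\
&\lesssim\log(2\jb{p}).
\end{align*}
The corresponding variance is $\lesssim(j+2)^22^j$. Thus the bound of Step 1 holds with $\alpha=0$ for $R_1$ and $R_2$, and with any $\alpha<-\frac12$ for $R_3$.

$\bullet$ Step 3: pathwise bounds. Let $\gamma'>0$ be small. An increment in $(t,x)$ multiplies the integrands by at most $C(|t-t'|+|x-x'|)^{2\gamma'}\prod_i\jb{p_i}^{8\gamma'}$, where the $p_i$ are the frequencies of the uncontracted factors. For an increment in $\eps$, telescope the product of the mollifiers and use $|\hat\varrho(\eps k)-\hat\varrho(\eps'k)|\lesssim|\eps-\eps'|^{\gamma'}\jb{k}^{\gamma'}$. In both cases, the bound on $s$ in~\eqref{eq:symbols} is replaced by $\jb{p}^{-6+8\gamma'}$. The integrals above still converge, and the exponents of $2^j$ increase by at most $C\gamma'$. The kernels at $\eps=0$ are obtained by replacing $\hat\varrho$ with $1$, which defines $\Xi_{0,L}$.

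All moments are equivalent in a fixed Wiener chaos. Apply Kolmogorov's criterion in $(t,x,\eps)$ to each block and sum over $j$. For the H\"older norm of $Y$ in time, use the increment bound of Step 1 and $\frac18>\frac1{16}$. One obtains moments of all orders for the suprema of the local sizes over a unit cube and over $\eps$, uniformly in the cube and in $L$. Choosing $\gamma'$ arbitrarily small, this holds with $\kappa$ replaced by any smaller positive number. Choosing $\gamma'=2\gamma$ with $C\gamma'<\kappa$, it holds for the $\gamma$-H\"older norm in $\eps$, with the given value of $\kappa$.

If $d=2$, then $s^{*n}\lesssim\jb{p}^{-6+\gamma'}$ for every $\gamma'>0$. The arguments of Steps 1 and 3 give any negative regularity for $Z$ and $W$, and any regularity below $2$ for $Y$ and $B$. The integral defining $c_{2,\eps}$ converges absolutely at $\eps=0$ and is H\"older continuous in $\eps$. The resonant products are then controlled by~\eqref{eq:para}, and the same conclusions hold.

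In both dimensions, take $p$-th moments and sum over the $L^d$ cubes of each torus and over $L$, or over the cubes of $\R^d$. The sums converge when $p\delta>d+1$. This proves~\eqref{eq:noise1} and~\eqref{eq:noise2}, and the first inequality in each of them also holds with $\kappa$ replaced by $\nu$. As $\delta$ is arbitrary, powers of $\MM_\delta L^\delta$ are harmless in the remaining steps.

$\bullet$ Step 4: proof of~\eqref{eq:noise3}. The field $Z_{\eps,L}$ is a mollification of $Z_{0,L}$, so $\|Z_{\eps,L}\|_{L^\infty}\lesssim\eps^{-1}\|Z_{0,L}\|_{-1/2-\kappa}$. Since $c_{1,\eps}\lesssim\eps^{-1}$, it follows that $\|W_{\eps,L}\|_0\lesssim(\MM_\delta L^\delta)^2\eps^{-2}$. Interpolation with the bound on $\|W_{\eps,L}\|_{-1-\nu}$ gives the estimate on $W$. The inequality $|\hat\varrho(\eps k)|^2\lesssim\eps^{-\nu}\jb{k}^{-\nu}$ gives $|c_{2,\eps}|\lesssim\eps^{-\nu}\int\jb{l}^{-3-\nu}dl$ for $d=3$, and $c_{2,\eps}$ is bounded for $d=2$.

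$\bullet$ Step 5: proof of~\eqref{eq:noise4}. By continuity, one may assume $\eps>0$. The fields $Z,W,Y,B,H$ with indices $L$ and $\infty$ coincide on $\{|x|<L/4\}$, so~\eqref{eq:vanish} gives the result for these components. The same applies, with regularity $-\frac32$, to the pointwise products
\[
YZ,\qquad BW-c_{2,\eps},\qquad YW-3c_{2,\eps}Z+\tfrac13AY_0.
\]
They differ from $R_1,R_2,R_3$ by paraproducts of the previous components. By~\eqref{eq:para}, the differences of the $R_i$ are therefore $\lesssim\MM_\delta^2e^{-c\sqrt L}$ in the norm $\|\cdot\|_{-3/2,\omega\rho_1}$. Interpolate with the bounds of Step 3 in which $\kappa$ is replaced by $\nu$. For some $\lambda\in(0,1)$, this gives the regularity required in the definition of $\|\Xi\|$, with the weight $\omega^\lambda\rho_1\gtrsim\omega$ and the factor $e^{-c\lambda\sqrt L}$. Enlarging $\MM_\delta$ completes the proof.
\end{proof}

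\end{document}
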